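# Saturation for regular weights of the classical groups, and Kostant's conjecture on $V_\rho\otimes V_\rho$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that tensor products for $\mathrm{Sp}(2n)$ and $\mathrm{Spin}(2n+1)$ are saturated whenever two of the three highest weights are regular. For $\mathrm{Spin}(2n+1)$ they are also saturated whenever a spin weight occurs. This settles the remaining classical cases of the Kapovich–Millson conjecture on regular weights, and the last open cases of Kostant's conjecture on $V_\rho\otimes V_\rho$. For every simple group we show that some dilation by a factor at most $6$ produces an invariant. The best known factor for $E_8$ was $3600$.

## 1. Introduction

Let $G$ be a simply connected complex simple group, with weight lattice $P$ and root lattice $Q$. Write $V_\lambda$ for the irreducible module with extremal weight $\lambda$. For $L=(\lambda,\mu,\nu)\in P^3$ put
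$$c(L)=\dim (V_\lambda\otimes V_\mu\otimes V_\nu)^G .$$
Malkin [Ma] explained geometrically why, in type $A$, these numbers count components of Spaltenstein varieties, with a view to other types. Such a description does not say when $c(L)\neq0$, which is the question studied here.

Call $L$ *feasible* if $\lambda+\mu+\nu\in Q$ and $c(NL)>0$ for some $N\ge1$. The second condition is given by known linear inequalities [Ku]. The saturation problem asks which feasible triples have $c(L)>0$.

### Previous results

- All feasible triples do in type $A$, by Knutson and Tao [KT]. The same holds in type $D$, by a September 2026 preprint of OpenAI [O].
- In types $B$ and $C$ this is false, but $c(2L)>0$ for feasible $L$ (Belkale–Kumar [BK], Sam [S], Hong–Shen [HS]).
- In general $c(k_G^2L)>0$, where $k_G$ is the least common multiple of the coefficients of the highest root (Kapovich–Millson [KM1]). This is the best known factor for $F_4,E_6,E_7,E_8$.
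- Kapovich and Millson [KM2] solved the problem for $\mathrm{Sp}(4)$ and $G_2$. They conjectured that $c(L)>0$ for all feasible $L$ when $G$ is simply laced. They also conjectured this for every $G$ when all three weights are regular.
- Kostant conjectured that $V_\nu\subset V_\rho\otimes V_\rho$ for every dominant $\nu\le2\rho$. Berenstein and Zelevinsky [BZ] proved this in type $A$. Chirivì, Kumar and Maffei [CKM] proved that the corresponding triples are feasible, and report a computer verification in the exceptional types. Type $D$ therefore follows from [O]. Types $B$ and $C$ remained open; see [BJ].

### New results

**Theorem 1.** *Let $G=\mathrm{Sp}(2n)$ or $\mathrm{Spin}(2n+1)$. If $L$ is feasible and two of its weights are regular, then $c(L)>0$.*

One regular weight is not enough. For $\mathrm{Sp}(4)$ the triple $((2,2),(2,2),(3,1))$ is feasible and has $c=0$, by [KM2].

**Theorem 2.** *Let $G=\mathrm{Spin}(2n+1)$. If $L$ is feasible and one of its weights is not a weight of $\mathrm{SO}(2n+1)$, then $c(L)>0$.*

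**Corollary 3.** *Kostant's conjecture and the Kapovich–Millson conjecture on regular weights hold in types $B_n$ and $C_n$.*

Together with the results quoted above, this establishes Kostant's conjecture in all types, and the conjecture on regular weights in all classical types. None of our proofs uses [O].

**Theorem 4.** *Let $G$ be any simple group and $L$ a feasible triple. Then $c(kL)>0$ for some $k$ that equals $1$ or a coefficient of the highest root. In particular $k\le6$, and $c(k_GL)>0$.*

| | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| saturation factor in [KM1] | 144 | 36 | 144 | 3600 |
| saturation factor from Theorem 4 | 12 | 6 | 12 | 60 |
| bound on the least $k$ | 4 | 3 | 4 | 6 |

We do not settle the conjectures of [KM2] for these four groups.

### Method

An extremal Littelmann path shows that the only obstruction to saturation comes from a subgroup of maximal rank (§3). This uses the folding of paths from [KM1] and an analogue of the "largest lift" of [KT]. For classical groups, a triple then splits into blocks, each obstructed only by parity (§4). Regularity lets us join obstructed blocks in pairs (§§5–6).

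The scheme is modelled on the Tutte–Gallai theory of matchings. Parity obstructions are also removed in pairs in Min's work on Newell–Littlewood numbers [Mi]. Detecting invariants by transversality goes back to Schofield and Belkale; compare [BK].

## 2. The tensor cone

Let $G$ be connected reductive, with maximal torus $T$ and Weyl group $W$. Let $E=P\otimes\mathbb R$, with dominant chamber $C$. Let $\Gamma(G)\subset E^3$ be the set of triples whose coadjoint orbits, for a compact form of $G$, contain elements with sum zero. We use the following standard facts [Ku].

- The set $\Gamma(G)$ is closed and $W^3$-invariant.
- Its dominant part is a rational polyhedral cone, of full dimension if $G$ is semisimple.
- A triple $L\in P^3$ lies in $\Gamma(G)$ exactly when $c(NL)>0$ for some $N\geq 1$.

Clearly $\Gamma(H)\subset\Gamma(G)$ for a connected reductive subgroup $H\supset T$.

**Lemma 5.** *For $L\in\Gamma(G)$ there are a Levi subgroup $H\supset T$ and a $W^3$-conjugate $L_1\in\Gamma(H)$ of $L$ with the following property. Every triple near $L_1$ whose sum lies in the span of the roots of $H$ belongs to $\Gamma(H)$.*

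*Proof.* Take three elements of the given orbits with sum zero. Let $H$ be the centralizer of a maximal torus of their common stabilizer. After conjugating, $H\supset T$.

The three elements lie in the compact form $\mathfrak h$ of the Lie algebra of $H$, and their common centralizer in $\mathfrak h$ is its centre. So the map that conjugates them independently and adds them is a submersion to $[\mathfrak h,\mathfrak h]$ at this point. Apply the implicit function theorem. ∎

## 3. Extremal paths

**Theorem 6.** *Let $G$ be semisimple of rank $n$. Let $\Omega\subset\Gamma(G)$ be $W^3$-invariant and open in $E^3$, and let $L\in\overline\Omega$ be feasible. Then there are linearly independent roots $\beta_1,\dots,\beta_n$ such that:*

*(a) $c(kL)>0$ for every $k\ge1$ with $kQ\subset\sum_j\mathbb Z\beta_j$;*

*(b) $\Omega$ meets $\Gamma(H)$ for every connected reductive subgroup $H\supset T$ having all the $\beta_j$ as roots.*

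### 3.1. Littelmann's rule

Paths are continuous piecewise linear maps $[0,1]\to E$. Write $\bar x$ for the dominant conjugate of $x$, and put $\nu^*=\overline{-\nu}$.

For dominant $\lambda$, order $W\lambda$ by the reverse $\prec$ of the Bruhat order on $W/W_\lambda$, so that $\lambda$ is the greatest element. A path is *monotone of shape $\lambda$* if its successive velocities lie in $W\lambda$ and increase.

For integral $\lambda$, such a path is an *LS path* if the following holds at each break time $\tau$. The two velocities are joined by a saturated chain whose steps $v\lambda\to vs_\gamma\lambda$ satisfy $\tau\langle\lambda,\gamma^\vee\rangle\in\mathbb Z$.

Littelmann's rule [L] says that, for dominant weights, $c(\lambda,\mu,\nu)$ is the number of LS paths of shape $\lambda$ that run from $\mu$ to $\nu^*$ inside $C$. Clearing denominators gives the following criterion.

> **(P)** A rational dominant triple lies in $\Gamma(G)$ if and only if some monotone path of shape $\lambda$, with rational break times, runs from $\mu$ to $\nu^*$ inside $C$.

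The next fact lets us work with chains in $W$ even when $\lambda$ is singular.

**Lemma 7.** *Let $\lambda$ be dominant integral. Suppose that $v$ covers $vs_\gamma$ in $W$ and that $\tau\langle\lambda,\gamma^\vee\rangle\in\mathbb Z$. Then $v\lambda$ and $vs_\gamma\lambda$ are equal, or are joined by a chain as in the definition of an LS path.*

*Proof.* The roots $\alpha$ with $\tau\langle\lambda,\alpha^\vee\rangle\in\mathbb Z$ form a root system. Its Weyl group $W'$ has a length function $\ell'$ and contains $W_\lambda$ as a standard parabolic subgroup. Let $v_0\in vW'$ send the positive roots of this system to positive roots. Put $e(y)=\ell(v_0y)-\ell'(y)$ for $y\in W'$.

For a reflection $s$ of $W'$, we have $ys>y$ in $W'$ exactly when $v_0ys>v_0y$ in $W$. Hence $e$ is weakly increasing on $W'$ and constant on cosets $yW_\lambda$. It also takes the same value at the two ends of the given cover.

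Join the minimal representatives of the two cosets by a saturated chain of minimal representatives in $W'$. The function $e$ is constant along this chain. So its translate by $v_0$ is saturated in $W/W_\lambda$. ∎

### 3.2. Unfolding

In §§3.2–3.3, $(\lambda,\mu,\nu)\in\Gamma(G)$ is rational and all three weights are strictly dominant. Put $W(x)=\{w\in W: wx\in C\}$.

A path with velocities in $W\lambda$ is *admissible* if, whenever its velocity changes from $a$ to $b$ at a point $x$, we have $wa\prec wb$ for all $w\in W(x)$.

**Lemma 8.** *If $p$ is admissible, then $\bar p$ is monotone. Every monotone path from $\mu$ inside $C$ equals $\bar p$ for some admissible $p$ with $p(0)=\mu$.*

*Proof.* Let $x\in C$ have stabilizer $W_J$, with longest element $w_J$. In each $W_J$-orbit in $W\lambda$, the $J$-antidominant element is the least and the $J$-dominant element is the greatest.

Suppose that $wp$ passes through $x$ with incoming and outgoing velocities $a\preceq b$. The velocities of $\bar p$ there are the least element of $W_Ja$ and the greatest element of $W_Jb$. This proves the first claim.

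Conversely, let a monotone path in $C$ break at $x$ with velocities $a\prec b$. Then $a$ and $w_Jb$ are least in their orbits. Projection to extremal coset representatives preserves the Bruhat order, so $a\preceq w_Jb$. The subword property then gives $ya\preceq yw_Jb$ for all $y\in W_J=W(x)$. Replacing the rest of the path by its image under $w_J$ therefore removes the break or makes it admissible. Admissibility is $W$-invariant, so we can do this at each break in turn. ∎

### 3.3. The maximal path

Fix a strictly dominant coweight $h$ and put
$$\varphi(x)=\langle\bar x,h\rangle=\max_{w\in W}\langle wx,h\rangle,\qquad F(p)=\int_0^1\varphi(p(t))\,dt .$$
The functional $F$ is convex. The monotone paths from $\mu$ to $\nu^*$ in $C$ form a nonempty compact set. By Lemma 8, $F$ attains a maximum on the admissible paths from $\mu$ to $W\nu^*$.

Let $p$ be a maximizer. Let its break times be $t_1<\dots<t_r$ and its velocities $a_0,\dots,a_r$. Put $d_j=a_j-a_{j-1}$ and $x_j=p(t_j)$. Then
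$$p(t)=\mu+ta_0+\sum_j\max(t-t_j,0)\,d_j.\tag{1}$$

Choose small disjoint intervals $I_j$ around the $t_j$, such that $W(p(t))\subset W(x_j)$ for $t\in I_j$. A *variation* of $p$ is a path with the same endpoints, obtained by moving the break times slightly. If $W(x_j)=\{w\}$, we also allow the brief insertion at the $j$th break of a velocity $b$ with $wa_{j-1}\prec wb\prec wa_j$. Sufficiently small variations are admissible, because $W(x)$ can only shrink when $x$ is perturbed.

**Lemma 9.** *If a convex combination $q$ of small variations, with positive coefficients, agrees with $p$ outside the $I_j$, then all these variations equal $p$.*

*Proof.* Let $w\in W(x_j)$. On $I_j$, the function $\langle wp(t),h\rangle$ is the maximum of two affine functions. The function $\langle wq(t),h\rangle$ is convex and agrees with it near both ends of $I_j$. So $\langle wq(t),h\rangle\ge\langle wp(t),h\rangle$ on $I_j$. Taking $w\in W(p(t))$ gives
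$$\varphi(q(t))\ge\langle wq(t),h\rangle\ge\varphi(p(t)).$$

By convexity and maximality, $F(q)\le F(p)$. So equality holds throughout, in particular at $t_j$. Hence $\langle wq,h\rangle$ has the least possible slope on $I_j$ before $t_j$, and the greatest possible slope after $t_j$. Every variation in the combination therefore has the same velocities as $p$. ∎

We draw three conclusions.

**(i) The $d_j$ are linearly independent.** A relation $\sum s_jd_j=0$ gives two variations with break times $t_j\pm\varepsilon s_j$. By (1), their average agrees with $p$ outside the $I_j$. So all $s_j=0$.

**(ii) For generic $\nu$, we have $r=n$ and every $x_j$ is regular.** Fix $\lambda$ and $\mu$. There are finitely many possible sequences $(a_0,\dots,a_r)$ with $r\le n$.

If $r<n$, then (1) confines $p(1)$ to a proper affine subspace. If $r=n$, the map $(t_1,\dots,t_n)\mapsto p(1)$ is an affine bijection. Each equation $\langle x_j,\alpha^\vee\rangle=0$ is nontrivial, since the coefficient of $t_j$ in it is $\langle a_{j-1},\alpha^\vee\rangle\ne0$.

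So it suffices that $\nu$ avoid finitely many proper affine subspaces. We assume this from now on.

**(iii) If $wx_j\in C$, then $wa_{j-1}\prec wa_j$ is a cover.** To simplify notation take $w=1$. Suppose that $B=\{b:a_{j-1}\prec b\prec a_j\}$ is nonempty. We claim that some convex combination of the vectors $b-a_{j-1}$, $b\in B$, lies in $\mathbb Rd_j$.

Otherwise there is a linear form $z$ with $z(d_j)=0$ and $z(b-a_{j-1})>0$ for all $b\in B$. Order the positive roots $\gamma$ by $z(\gamma)/\langle\gamma,h\rangle$, breaking ties by a generic perturbation of $z$. This is a reflection order.

By Dyer's theorem [D], for any reflection order, every Bruhat interval has a saturated chain with increasing labels. Take such a chain from $a_{j-1}$ to $a_j$. Each step adds a positive multiple of its label. The first label has $z>0$, so all labels do. This contradicts $z(d_j)=0$ and proves the claim.

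Write $b-a_{j-1}=\sum_is_i^bd_i$. Move each $t_i$ to $t_i+\varepsilon s_i^b$, and use the velocity $b$ for time $\varepsilon$ just before the new $j$th break. This preserves the endpoint, so it is a variation $p^b\ne p$. In the convex combination from the claim, the $s_i^b$ average to zero for $i\neq j$. The same combination of the $p^b$ thus agrees with $p$ outside the intervals. This contradicts Lemma 9.

### 3.4. Proof of Theorem 6

By (i)–(iii), $a_j=s_{\beta_j}a_{j-1}$ for linearly independent roots $\beta_1,\dots,\beta_n$. The $t_j$ are rational by (1).

Let $H$ have all the $\beta_j$ as roots. Each $d_j$ is a positive multiple of whichever of $\pm\beta_j$ is positive on $x_j$. Hence $p$ is also admissible for $H$. Lemma 8 and (P), applied to $H$, give
$$(a_0,\mu,-p(1))\in\Gamma(H).\tag{2}$$
This triple is $W^3$-conjugate to $(\lambda,\mu,\nu)$.

Next refine the velocities of $\bar p$ to a saturated chain in $W$. Consider a step $v\to vs_\gamma$ occurring at time $\tau$. It is of one of two kinds.

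1. It comes from a break of $p$. Then $\tau=t_j$ and $\langle\lambda,\gamma^\vee\rangle=\pm\langle a_{j-1},\beta_j^\vee\rangle$.
2. It comes from folding at a wall, where we refine using simple reflections that fix $\bar p(\tau)$. Then $p$ has some velocity $a_j$ at $\tau$, and $\langle\lambda,\gamma^\vee\rangle=\pm\langle a_j,\alpha^\vee\rangle$ for a root $\alpha$ with $\langle p(\tau),\alpha^\vee\rangle=0$.

Now let $L$ be as in Theorem 6. We may assume that it is dominant. Approximate it by generic, rational, strictly dominant triples in $\Omega$, and construct $p$ for each. Pass to a subsequence along which all the roots and Weyl group elements above are constant and all the times converge. Statement (b) follows from (2).

For (a), take the limit and multiply by $k$. We keep the same notation for the resulting data, so that now $(\lambda,\mu,\nu)=kL$. By (1),
$$\sum_j(1-t_j)\langle a_{j-1},\beta_j^\vee\rangle\,\beta_j=\mu+a_0-p(1)\in kQ\subset\sum_j\mathbb Z\beta_j.$$
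Hence $t_j\langle a_{j-1},\beta_j^\vee\rangle\in\mathbb Z$, and $t_jd_j\in Q$.

By (1) again, $p(t)\in ta_j+P$ on the segment with velocity $a_j$. So $\langle p(\tau),\alpha^\vee\rangle=0$ implies $\tau\langle a_j,\alpha^\vee\rangle\in\mathbb Z$.

Thus $\tau\langle\lambda,\gamma^\vee\rangle\in\mathbb Z$ for steps of both kinds. By Lemma 7, $\bar p$ is an LS path, and $c(kL)>0$. ∎

### 3.5. Proof of Theorem 4

Apply Theorem 6 with $\Omega$ the interior of $\Gamma(G)$. Let $k$ be the exponent of the finite group $Q/\sum\mathbb Z\beta_j$.

A character of order $k$ of this group is given by a point $x\in E^*$ with all $\beta_j(x)\in\mathbb Z$, whose order modulo the coweight lattice is $k$. Such a point is a vertex of the affine root arrangement. It is therefore conjugate under the affine Weyl group to $0$ or to some $\omega_i^\vee/m_i$, where $\sum m_i\alpha_i$ is the highest root. Hence $k=1$ or $k=m_i$. ∎

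## 4. Indecomposable triples

Let $V$ carry a nondegenerate symmetric or alternating form, and let $G(V)$ be $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$ accordingly. Use the standard coordinates $E=\mathbb R^n$, where $n=\lfloor\dim V/2\rfloor$. Write $\Gamma(V)=\Gamma(G(V))$.

In §§4–6, *integral* means that all $3n$ coordinates of a triple are integers. An integral triple is *odd* if $\dim V$ is even and the sum of its coordinates is odd. An integral triple in $\Gamma(V)$ is feasible exactly when it is not odd. A *neighbour* of a triple is obtained by changing one coordinate by $\pm1$.

Let $V=V'\perp V''$ with $\dim V'$ even. Concatenating coordinates embeds $\Gamma(V')\times\Gamma(V'')$ in $\Gamma(V)$. A triple is *decomposable* if it is $W^3$-conjugate to such a concatenation with $V',V''\neq0$. This is a closed condition. Up to $W^3$, every triple in $\Gamma(V)$ is a concatenation of indecomposable *blocks*, at most one of which has odd dimension.

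Every proper Levi subgroup has a general linear factor. So Lemma 5 gives the following alternative.

> **(A)** A triple in $\Gamma(V)$ is either an interior point, or conjugate to a concatenation $(L',L'')$ in which $V'\ne0$ and some signed sum of all the coordinates of $L'$ vanishes. Here $V''=0$ is allowed.

**Lemma 10.** *If an interior point of the segment between two neighbouring integral triples lies in $\Gamma(V)$, then the whole segment does.*

*Proof.* Use induction on $\dim V$. Points of the open segment have exactly one non-integral coordinate. If one of them satisfies the second case of (A), that coordinate belongs to $L''$, and we apply the induction hypothesis to $V''$. Otherwise $\Gamma(V)$ meets the open segment in a set that is both open and closed. ∎

**Proposition 11.** *Let $L\in\Gamma(V)$ be integral and indecomposable.*

*(a) If $L$ is not odd, then $c(L)>0$.*

*(b) If $L$ is odd, or $\dim V$ is odd, then $c(\tilde L)>0$ for every neighbour $\tilde L$ of $L$.*

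*Proof.* The groups $\mathrm{SO}(1)$ and $\mathrm{SO}(2)$ are immediate, so assume that $G(V)$ is semisimple. Let $\Omega$ be the set of indecomposable interior points of $\Gamma(V)$.

We first show that every feasible triple in $\overline\Omega$ has $c>0$. Take the roots $\beta_j$ of Theorem 6. Form a graph on $\{1,\dots,n\}$ with an edge $ab$ for each $\beta_j=\pm e_a\pm e_b$.

- Suppose that $\dim V$ is even. The graph is connected, since otherwise Theorem 6(b) gives a decomposable point of $\Omega$. After sign changes of the coordinates, the roots of a spanning tree generate the lattice of integer vectors with sum $0$. The remaining root has coordinate sum $\pm2$. So the $\beta_j$ generate $Q$.
- Suppose that $\dim V$ is odd. Every component of the graph contains a vertex $a$ such that $\pm e_a$ is one of the $\beta_j$. Otherwise that component defines a summand $V'$, and again $\Omega$ has a decomposable point. So the $\beta_j$ generate $\mathbb Z^n=Q$.

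In both cases Theorem 6(a) applies with $k=1$.

The set $\Gamma(V)$ is the closure of its interior, and decomposability is a closed condition. So $L\in\overline\Omega$, which proves (a).

In case (b), $L$ is an interior point by (A). By Lemma 10 the segment from $L$ to $\tilde L$ lies in $\Gamma(V)$. No point of the open segment is decomposable: otherwise Lemma 10, applied to the factor containing the non-integral coordinate, would show that $L$ is decomposable. By (A) the open segment therefore lies in $\Omega$. Thus $\tilde L\in\overline\Omega$, and $\tilde L$ is feasible. ∎

## 5. Invariants and transversality

The standard basis of $V$ is indexed by $\pm1,\dots,\pm n$, together with $0$ if $\dim V$ is odd. A *weighted basis of type $\lambda\in\mathbb Z^n$* is a $G(V)$-translate $(v_a)$ of this basis, with *weights* $x_{\pm j}=\pm\lambda_j$ and $x_0=0$.

Call $\lambda$ *separated* if the $x_a$ are pairwise distinct. For $\mathrm{Sp}(2n)$ and $\mathrm{SO}(2n+1)$ this means that $\lambda$ is regular.

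Fix a large integer $N$. For $i=1,2,3$, let $U_i$ have a basis $u_p$, indexed by $p\in\mathbb Z+\frac12$ with $|p|<N$. Give it a form of the same symmetry as $V$, with $\langle u_p,u_{-p}\rangle=1$ for $p>0$ and $\langle u_p,u_q\rangle=0$ for $p+q\neq0$. For $y=\sum y_pu_p$, let $\operatorname{ord}y$ be the largest $p$ with $y_p\ne0$.

Put $U=U_1\perp U_2\perp U_3$. The space $\operatorname{Hom}(V,U)=V^*\otimes U$ carries a nondegenerate symmetric form. We write its elements as $f=(f_1,f_2,f_3)$.

Given an integral triple $L$, choose three weighted bases of types $\lambda,\mu,\nu$. Using the $i$th basis, put
$$M_i=\{f_i\in\operatorname{Hom}(V,U_i):\ \operatorname{ord}f_i(v_a)<x_a\text{ for all }a\}.$$
Then $M=M_1\oplus M_2\oplus M_3$ is maximal isotropic. So is $\operatorname{Hom}(V,\Lambda)$, for every maximal isotropic $\Lambda\subset U$. Put
$$K=M\cap\operatorname{Hom}(V,\Lambda).$$

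The variety of all such $\Lambda$ has one component in the symplectic case and two in the orthogonal case. For a component $X$, let $\kappa(L,X)$ be the generic value of $\dim K$, as the bases and $\Lambda\in X$ vary. It is also the minimal value.

We use two standard facts about maximal isotropic subspaces. The parity of $\dim K$ is constant in connected families. It changes if $M$ is replaced by a maximal isotropic subspace meeting $M$ in a hyperplane.

**Lemma 12.** *We have $c(L)>0$ if and only if $\kappa(L,X)=0$ for some component $X$.*

*Proof.* Let $\mathbb S$ be the spin module of $\operatorname{Hom}(V,U)$. It is the tensor product of the spin modules of the $\operatorname{Hom}(V,U_i)$. Two maximal isotropic subspaces are transversal exactly when their pure spinors pair nontrivially under the invariant form on $\mathbb S$ [Ch].

The pure spinor of $M_i$ spans a line stable under a Borel subgroup of $G(V)$. With $e_{-a}=-e_a$, its weight is
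$$-\tfrac12\sum_a(N+x_a)e_a=-\sum_{a>0}x_ae_a .$$
So, as the bases vary, the pure spinors of $M$ span a copy of $(V_\lambda\otimes V_\mu\otimes V_\nu)^*$.

By skew Howe duality [H], the multiplicity spaces in $\mathbb S$ of the full isometry group of $V$ are irreducible under $\operatorname{Lie}G(U)$. Apply this to the trivial character and, in the orthogonal case, to the determinant. The corresponding spaces contain the pure spinors of $\operatorname{Hom}(V,\Lambda)$ for $\Lambda$ in the respective components. Hence these pure spinors span $\mathbb S^{G(V)}$.

A submodule of $\mathbb S$ has a nonzero invariant exactly when it pairs nontrivially with $\mathbb S^{G(V)}$. The lemma follows. ∎

Using bases adapted to $V'\perp V''$, we obtain for concatenations
$$\kappa((L',L''),X)\le\kappa(L',X)+\kappa(L'',X).\tag{3}$$

In the orthogonal case, let $r_i$ be the isometry of $U$ that exchanges $u_{1/2}$ and $u_{-1/2}$ in $U_i$. It exchanges the two components. If the $i$th basis has no zero weight, then $r_iM=M$. Consequently, in both the symplectic and the orthogonal case:

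> **(B)** If $\dim V$ is even, one weight of $L$ is separated, and $c(L)>0$, then $\kappa(L,X)=0$ for every $X$.

If instead $x_0$ is the only zero weight of the $i$th basis, then $M\cap r_iM$ is a hyperplane of $M$. It is defined by the vanishing of the $u_{-1/2}$-coordinate of $f_i(v_0)$.

**Lemma 13.** *Let $L\in\Gamma(V)$ be integral and indecomposable, with $\lambda$ and $\mu$ separated. Assume one of the following:*

- *$L$ is odd, and $X$ is any component;*
- *$\dim V$ is odd, and $X$ is opposite to a component on which $\kappa(L,\cdot)=0$.*

*Then generically $K$ is a line $\mathbb Cf$. Moreover, for each $i$ and each weight $x$ of the $i$th basis, some basis vector $v$ of weight $x$ satisfies $\operatorname{ord}f_i(v)=x-\frac12$.*

In the second case such a component exists, by Proposition 11(a) and Lemma 12.

*Proof.* Fix $i$ and an index $a\ne0$. Lower $x_a$ by $1$ and raise $x_{-a}$ by $1$. This gives a neighbour $\tilde L$ and, with the same bases, a subspace $\tilde M$. The intersection $M\cap\tilde M$ is the hyperplane of $M$ on which the $u_{x_a-1/2}$-coordinate of $f_i(v_a)$ vanishes.

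By Proposition 11(b), $c(\tilde L)>0$. We claim that $\kappa(\tilde L,X)=0$. If $\dim V$ is even, this follows from (B), because one of $\lambda,\mu$ is unchanged. If $\dim V$ is odd, $\kappa(\tilde L,\cdot)$ is odd on the component opposite to $X$, so it must vanish on $X$.

Hence, generically, $\dim K$ is odd and $K$ meets the hyperplane in $0$. So $K$ is a line, and its generator has the required order at $v_a$.

It remains to treat the case where $x=0$ and $v_0$ is the only basis vector of that weight. The same argument applies with $\tilde M=r_iM$. ∎

## 6. Joining two blocks

**Proposition 14.** *Let $L=(L',L'')$ be a concatenation of two integral indecomposable blocks, on $V=V'\perp V''$. Suppose that $L'$ is odd, and that either $L''$ is odd or $\dim V''$ is odd. If the weights $\lambda,\mu$ of $L$ are separated, then $c(L)>0$.*

*Proof.* Suppose that $c(L)=0$. Choose a component $X$ as in Lemma 13 for $L''$. Fix generic weighted bases of $V'$ and of $V''$, and use their unions as bases of $V$.

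For $\Lambda$ in a dense Zariski open set $O\subset X$, the conclusion of Lemma 13 holds for both blocks. Let $f:V'\to\Lambda$ and $g:V''\to\Lambda$ be the generators, chosen locally as holomorphic functions of $\Lambda$. Extending them by zero to $V$, we have $K=\mathbb Cf\oplus\mathbb Cg$.

**Step 1: an orthogonality relation.** We show that, for all $\Lambda\in O$ and each $i$,
$$\langle f_i(v),g_i(w)\rangle=0\qquad(v\in V',\ w\in V'').\tag{4}$$

Let $\eta\in\operatorname{Lie}G(V)$. Translate the $i$th basis so that $M_i$ becomes $M_ie^{t\eta}$. The intersection with $\operatorname{Hom}(V,\Lambda)$ stays nonzero, by Lemma 12. By parity and semicontinuity it has dimension $2$ for small $t$. So $f$ extends to a holomorphic section of these intersections.

Differentiating at $t=0$ gives $f_i\eta\in M+\operatorname{Hom}(V,\Lambda)$. Both summands are isotropic and contain $g$. Hence $f_i\eta$ is orthogonal to $g_i$. The block $V''\to V'$ of $\eta$ is arbitrary, so (4) follows.

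**Step 2: varying $\Lambda$.** Put $\mathfrak q_i=\{\xi_i\in\operatorname{Lie}G(U_i):\xi_iM_i\subset M_i\}$. Let $B_i$ be the space of bilinear forms on $V'\times V''$ of the shape
$$(v,w)\longmapsto\langle\xi_if_i(v),g_i(w)\rangle,\qquad\xi_i\in\mathfrak q_i .$$
We show that the sum $B_1+B_2+B_3$ is direct.

Let $\xi=(\xi_1,\xi_2,\xi_3)$ give three forms with sum zero. The map $f+g:V\to U$ is injective, since its first component sends the vectors of the first basis to vectors of distinct orders. On its image, define $\theta$ to be $\xi$ on $f(V')$ and $0$ on $g(V'')$.

By the assumption on $\xi$, we have $\langle\theta y,y'\rangle+\langle y,\theta y'\rangle=0$ on this image. So $\theta$ extends to an element of $\operatorname{Lie}G(U)$.

Differentiate along the curve $e^{t\theta}\Lambda$. The maps $\dot f-\xi f$ and $\dot g$ take values in $\Lambda$ and lie in $M$. Therefore
$$\dot f\in\xi f+\mathbb Cf,\qquad\dot g\in\mathbb Cg.\tag{5}$$
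Differentiating (4) now shows that each of the three forms is zero.

**Step 3: a dimension count.** For $p+q\ge0$, define $\xi_{pq}\in\operatorname{Lie}G(U_i)$ by
$$\langle\xi_{pq}y,z\rangle=y_pz_q\mp y_qz_p,$$
with the minus sign in the orthogonal case and the plus sign in the symplectic case. It sends $u_p$ into $\mathbb Cu_{-q}$ and $u_q$ into $\mathbb Cu_{-p}$, and kills the other basis vectors. It does not raise orders, so it lies in $\mathfrak q_i$.

Let $i\in\{1,2\}$ and put $p_a=x_a-\frac12$. Consider pairs $(a,b)$ with $v_a\in V'$ and $v_b\in V''$. The weights are distinct, and those of each block are symmetric about $0$. So exactly half of these pairs have $x_a+x_b>0$, and for them $p_a+p_b\ge0$.

For such a pair, take the form given by $\xi_{p_ap_b}$. By Lemma 13 it is nonzero at $(v_a,v_b)$. It vanishes at every other pair $(v_c,v_d)$ with $p_c+p_d\le p_a+p_b$. These forms are therefore linearly independent, and
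$$\dim B_1,\ \dim B_2\ \ge\ \tfrac12\dim V'\dim V''.$$
By Step 2, $B_3=0$ for every $\Lambda\in O$.

**Step 4: the contradiction.** Use the third basis. It has a weight $x>0$ on $V'$. Otherwise the third weight of $L'$ is zero, the first two are conjugate up to sign, and $L'$ is not odd.

Let $x'$ and $x''$ be weights on $V'$ and $V''$ with $x'+x''>0$. Evaluate the form given by $\xi_{x'-1/2,\,x''-1/2}$ on the basis vectors supplied by Lemma 13. The value is nonzero if $x'\neq x''$, and also if $V$ is symplectic. Since $B_3=0$, the only remaining case is that $V$ is orthogonal and all weights of the third basis are $\pm x$.

In that case let $U^0\subset U_3$ be spanned by the $u_p$ with $|p|<x$. Then $\mathfrak{so}(U^0)\subset\mathfrak q_3$. Take $v\in V'$ and $w\in V''$ of weight $x$ as in Lemma 13. Let $y,z\neq0$ be the components of $f_3(v),g_3(w)$ in $U^0$. Since $B_3=0$, we have $y\wedge z=0$ for all $\Lambda\in O$.

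For the same reason, (5) applies to $\xi=(0,0,\xi_3)$ for every $\xi_3\in\mathfrak{so}(U^0)$. Differentiating $y\wedge z=0$ gives $\xi_3y\wedge z=0$. So the line $\mathbb Cy$ is stable under $\mathfrak{so}(U^0)$.

This forces $x=1$ and $y\in\mathbb Cu_{1/2}$ for all $\Lambda\in O$. But $r_1r_3$ preserves $M$ and $X$, and it exchanges the two coordinates of $y$. Taking $\Lambda\in O\cap r_1r_3O$ gives a contradiction. ∎

**Proof of Theorem 1 for weights in $\mathbb Z^n$.** We may assume that $\lambda$ and $\mu$ are separated. Split $L$ into indecomposable blocks, and group the odd blocks in pairs.

If $\dim V$ is even, the number of odd blocks is even, because $L$ is feasible. If $\dim V$ is odd and one odd block is left over, pair it with the block of odd dimension.

Each pair has $c>0$ by Proposition 14. Each remaining block has $c>0$ by Proposition 11(a). By (B), the pieces of even dimension have $\kappa=0$ on every component. At most one piece has odd dimension, and it has $\kappa=0$ on some component. Now (3) and Lemma 12 give $c(L)>0$. ∎

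## 7. Spin weights

We now prove Theorem 2. Put $s=(\frac12,\dots,\frac12)$. The root lattice of $\mathrm{Spin}(2n+1)$ is $\mathbb Z^n$, so exactly two weights of $L$ are half-integral. We may write
$$L=(\lambda+s,\ \mu+s,\ \nu)$$
with $\lambda,\mu,\nu$ partitions having at most $n$ parts. We use the letters $B$ and $C$ to distinguish $\mathrm{Spin}(2n+1)$ from $\mathrm{Sp}(2n)$. These groups have the same cone $\Gamma$, since criterion (P) depends only on $W$; see also [BK].

**Step 1: a character identity.** Let $A_\gamma=\sum_w(-1)^{\ell(w)}e^{w\gamma}$, and let $\Sigma=\prod_j(e^{e_j/2}+e^{-e_j/2})$. We have $\rho_C=\rho_B+s$ and $A_{\rho_C}=\Sigma A_{\rho_B}$. Weyl's formula gives
$$\chi^B_{\lambda+s}=\Sigma\,\chi^C_\lambda,\qquad\chi^B_\nu=\frac{\Sigma A_{\nu+\rho_B}}{A_{\rho_C}}=\sum_{\nu'}\chi^C_{\nu'}.$$
Here $\nu'$ runs over the partitions with $\nu-\nu'\in\{0,1\}^n$. The other terms vanish because $\nu'+\rho_C$ is then singular. All modules are self-dual, so multiplying the two identities gives
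$$c^B(\lambda+s,\mu+s,\nu)=\sum_{\nu'}c^C(\lambda,\mu,\nu').\tag{6}$$

Let $R$ be the box $\prod_j[\max(\nu_j-1,0),\nu_j]$. Sorting the coordinates of a point of $R$ into decreasing order keeps it in $R$. So it suffices to find an integer point $\xi\in R$ with $c^C(\lambda,\mu,\xi)>0$.

**Step 2: a real point.** Consider the set of $t\in[0,1]$ for which some $\xi$ satisfies
$$(\lambda+ts,\mu+ts,\xi)\in\Gamma,\qquad\max(\nu_j-1+t,0)\le\xi_j\le\nu_j .$$
This set is closed and contains $1$. Suppose that its minimum $t$ is positive.

Apply Lemma 5 to the corresponding triple. It gives a Levi subgroup $\prod\mathrm{GL}(r_l)\times\mathrm{Sp}(2n_0)$. After a signed permutation of the coordinates of each weight, any small change that preserves the coordinate sum of each general linear block stays in $\Gamma$.

A block of size $r$ consists of the spectra of Hermitian matrices with $Y_1+Y_2+Y_3=0$. The matrices $Y_1,Y_2$ are invertible because $t>0$. Let $n_i^+$ and $n_i^-$ be the numbers of positive and negative eigenvalues of $Y_i$.

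We have $\sum_in_i^+\ge r$. Otherwise some nonzero vector lies in the nonpositive spectral subspaces of all three matrices, and the sum of the three Hermitian forms is negative on it. Similarly $\sum_in_i^-\ge r$. Hence
$$d:=n_1^++n_2^+-r=r-n_1^--n_2^-\quad\text{satisfies}\quad-n_3^+\le d\le n_3^-.$$

Replacing $t$ by $t-\varepsilon$ changes the coordinate sum of the block by $-\varepsilon d$. If $d\ge0$, compensate by raising $d$ negative coordinates of the third weight by $\varepsilon$. If $d<0$, lower $|d|$ positive ones by $\varepsilon$. In either case, each $\xi_j$ that changes is positive and decreases by $\varepsilon$.

This contradicts the minimality of $t$. So $(\lambda,\mu,\xi)\in\Gamma$ for some $\xi\in R$.

**Step 3: an integer point.** Among these $\xi$, choose one maximizing $\sum\xi_j^2$. Suppose that some coordinate is not an integer, and apply Lemma 5 again.

If this coordinate belongs to the symplectic factor, it can be moved in both directions. If it belongs to a general linear block, that block contains a second non-integral coordinate, because its sum is zero. The two can then be moved together in both directions. Either case contradicts the strict convexity of $\sum\xi_j^2$. So $\xi$ is an integer point.

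**Step 4: correcting the parity.** Split $(\lambda,\mu,\xi)$ into indecomposable symplectic blocks. As in Step 4 of §6, each odd block contains a coordinate $\xi_j\ne0$. The $j$th side of $R$ then has length $1$.

Move one such coordinate in each odd block to the other end of its side. By Proposition 11, every block now has $c^C>0$. By (3) and Lemma 12, so does their concatenation.

By (6), this proves Theorem 2. It also completes the proof of Theorem 1. ∎

**Proof of Corollary 3.** The conjecture on regular weights is a special case of Theorem 1. For dominant $\nu\le2\rho$, [CKM] shows that $V_{N\nu}\subset V_{N\rho}\otimes V_{N\rho}$ for some $N\ge1$. So $(\rho,\rho,\nu^*)$ is feasible. Since $\rho$ is regular, Theorem 1 gives $V_\nu\subset V_\rho\otimes V_\rho$. ∎

## References

- [BK] P. Belkale, S. Kumar, *Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups*, J. Algebraic Geom. 19 (2010).
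- [BZ] A. Berenstein, A. Zelevinsky, *Triple multiplicities for $sl(r+1)$ and the spectrum of the exterior algebra of the adjoint representation*, J. Algebraic Combin. 1 (1992).
- [BJ] R. Biswal, S. Jeralds, *Components of $V(m\rho)\otimes V(n\rho)$*, arXiv:2605.29802.
- [Ch] C. Chevalley, *The Algebraic Theory of Spinors*, Columbia University Press, 1954, Chapter III.
- [CKM] R. Chirivì, S. Kumar, A. Maffei, *Components of $V(\rho)\otimes V(\rho)$*, Transform. Groups 22 (2017).
- [D] M. Dyer, *Hecke algebras and shellings of Bruhat intervals*, Compositio Math. 89 (1993).
- [HS] J. Hong, L. Shen, *Tensor invariants, saturation problems, and Dynkin automorphisms*, Adv. Math. 285 (2015).
- [H] R. Howe, *Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond*, Israel Math. Conf. Proc. 8 (1995).
- [KM1] M. Kapovich, J. Millson, *A path model for geodesics in Euclidean buildings and its applications to representation theory*, Groups Geom. Dyn. 2 (2008).
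- [KM2] M. Kapovich, J. Millson, *Structure of the tensor product semigroup*, Asian J. Math. 10 (2006); arXiv:math/0508186.
- [KT] A. Knutson, T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999).
- [Ku] S. Kumar, *A survey of the additive eigenvalue problem*, Transform. Groups 19 (2014).
- [L] P. Littelmann, *A Littlewood–Richardson rule for symmetrizable Kac–Moody algebras*, Invent. Math. 116 (1994).
- [Ma] A. Malkin, *Tensor product varieties and crystals: GL case*, arXiv preprint, March 2001.
- [Mi] J. Min, *Proof of the Newell–Littlewood saturation conjecture*, Sém. Lothar. Combin. 93B (2025), Article 44.
- [O] OpenAI, *Tensor saturation for even spin groups*, preprint, September 2026, github.com/openai/math.
- [S] S. Sam, *Symmetric quivers, invariant theory, and saturation theorems for the classical groups*, Adv. Math. 229 (2012).
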